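\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[A closing lemma with at most one exception]{Density of minimal hypersurfaces: a closing lemma with at most one exception}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Enlarge the metric of a closed manifold $M^{n+1}$, $n+1\geq 3$, inside an open set $U$. We prove that either the old metric or the new one has a closed embedded minimal hypersurface that intersects $U$. Neither metric has to be generic. More generally, given enlargements in $m$ disjoint open sets, one of the $2^m$ resulting metrics has an embedded minimal hypersurface of controlled area that intersects all $m$ sets. It follows that minimal hypersurfaces are dense for all metrics outside a countable union of graphs of codimension one, and almost surely for metrics built by tossing coins.
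\end{abstract}

\maketitle

\section{Introduction}

Min-max theory supplies many closed minimal hypersurfaces, but it gives little direct information on where they lie. The problem behind this paper is:

\medskip

{\bf Question}: \textit{For which metrics on a closed manifold is the union of all closed embedded minimal hypersurfaces dense? Is it dense for every metric?}

\medskip

Irie, Marques and Neves \cite{imn} proved density for a $C^\infty$-generic metric on $M^{n+1}$, $3\leq n+1\leq 7$. The core of their proof is a closing lemma: if a bumpy metric is continuously enlarged inside an open set $U$, then at \emph{some} moment a minimal hypersurface intersects $U$. We show that this happens at \emph{every} moment with at most one exception, for every initial metric and in every dimension $n+1\geq3$. We also treat several open sets at once.

A \emph{bump} in $U$ is a smooth symmetric $2$-tensor $h\geq0$, compactly supported in $U$, that is positive definite at some point. An example is $fg$, where $f\in C^\infty_c(U)$ is nonnegative and not identically zero. Closed embedded minimal hypersurfaces are allowed to be disconnected. They are smooth if $n+1\leq7$, and in higher dimensions they may have a singular set of dimension at most $n-7$ (see Section 2).

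\medskip

{\bf Main Theorem}: \textit{Let $(M^{n+1},g)$ be any closed connected Riemannian manifold, $n+1\geq3$. Let $U_1,\dots,U_m$ be pairwise disjoint open sets, and let $h_i$ be a bump in $U_i$. Then at least one of the $2^m$ metrics
$$
g_I=g+\sum_{i\in I}h_i,\qquad I\subset\{1,\dots,m\},
$$
has a closed embedded minimal hypersurface $\Sigma$ that intersects each of the sets $U_1,\dots,U_m$.}

\textit{Moreover, there are $r_0,C>0$, depending only on $(M,g)$, with the following property. If $0<t\leq1$, $0<r\leq r_0$, and each $h_i$ satisfies $h_i\geq tg$ on some ball of radius $2r$, then $I$ and $\Sigma$ can be chosen so that}
$$
\area_{g_I}(\Sigma)\leq \frac Cr\Big(\frac mt\Big)^{1/n}.
$$

\medskip

The case $m=1$ gives the closing lemma announced above.

\medskip

{\bf Corollary A}: \textit{Let $g$ be any metric on $M$ and $h$ any bump in $U$. There is at most one $s\in\R$ such that $g+sh$ is a metric with no closed embedded minimal hypersurface intersecting $U$. For every $\Lambda>0$, the set of $s\in[0,1]$ for which there is no such hypersurface of area at most $\Lambda$ has diameter at most $C(g,h)\Lambda^{-n}$.}

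\medskip

Letting $U$ run over a countable basis, we see that the metrics for which density fails form a countable union of graphs: each of these sets meets every line of a certain direction at most once. Since the Main Theorem needs no continuous parameter, it also applies to discrete random perturbations.

\medskip

{\bf Corollary B}: \textit{Say that a metric has property $(D)$ if it has a sequence of closed embedded minimal hypersurfaces converging to $M$ in the Hausdorff distance.}
\begin{enumerate}
\item[(i)] \textit{Let $g$ be any metric and let $h_1,h_2,\dots$ be bumps such that $\sum_j\|h_j\|_{C^l}<\infty$ for all $l$, and such that every nonempty open set contains the support of some $h_j$. Let $\xi_j\in[0,1]$ be independent, identically distributed and not almost surely constant, for instance coin tosses. Then $g+\sum_j\xi_jh_j$ has property $(D)$ almost surely.}
\item[(ii)] \textit{Property $(D)$ is $C^\infty$-generic in the space of all metrics, and in every conformal class.}
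\end{enumerate}

\medskip

Part (ii) contains the theorem of \cite{imn}. That theorem rests on the Weyl law of Liokumovich, Marques and Neves \cite{lmn} and on an argument of Irie \cite{irie} for Reeb flows. Marques, Neves and Song \cite{mns} refined it to equidistribution, and Gaspar and Guaraco \cite{gg-weyl} reproved it with the Allen--Cahn equation. Li \cite{li} found infinitely many minimal hypersurfaces for generic metrics in higher dimensions, and Li and Wang \cite{li-wang} proved generic density in dimension eight. Jiao and Zou \cite{jiao-zou} obtained generic density of tangent planes in dimension three, and De Rosa and Halavati \cite{derosa-halavati} obtained equidistribution of tangent planes for anisotropic perturbations of area. In all these works the metric or the integrand is selected from a continuum, by an intermediate value, measure or category argument. They give no information on a finite set of metrics prescribed in advance. Song's solution of Yau's conjecture \cite{song} holds for every metric when $3\leq n+1\leq7$, but it does not place a hypersurface in a given small ball.

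We use the Allen--Cahn min-max theory of Guaraco \cite{guaraco} and Gaspar--Guaraco \cite{gg}, with the regularity theory of Hutchinson, Tonegawa and Wickramasekera (\cite{ht}, \cite{tw}, \cite{wick}). Neither the Weyl law nor bumpy metrics are needed. We rely only on the sublinear growth of the widths, which goes back to Gromov \cite{gromov} and Guth \cite{guth}. The idea of playing this growth against a Lusternik--Schnirelmann inequality comes from Marques--Neves \cite{mn}, and Song \cite{song-dichotomy} used the Gromov--Guth bounds in place of the Weyl law to prove a density theorem. The way small gaps between widths lead to an area bound parallels the quantitative closing lemmas of Hutchings \cite{hutchings}. The algebra of cubical diagrams that we use is standard (compare \cite{goodwillie}).

We do not answer the second half of the Question. The one exceptional parameter in Corollary A is not ruled out, and we know no example in which it occurs.

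Here is the idea of the proof when $m=1$. Suppose that the minimal hypersurfaces of $g$ and of $g+h$ all avoid $U$. Then the two area functionals are ordered, they have the same critical points, and they essentially agree near those points. As the level rises, their sublevel sets are built by attaching the same cells. So the inclusion of one sublevel set in the other is an isomorphism in homology, and the two metrics have the same widths. The metrics between $g$ and $g+h$ play no role. On the other hand, a hypersurface that bisects a ball where $h>0$ has more area for $g+h$ than for $g$, by a definite amount $\delta$. Hence the $k$-th width of $g+h$ exceeds the $(k-1)$-th width of $g$ by $\delta$. The widths then grow linearly, which is false. For general $m$, the inclusion is replaced by a cube of $2^m$ sublevel sets. If every critical point misses at least one $U_i$, the total complex of this cube is acyclic, and this again forces linear growth.

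\section{Preliminaries}

From now on $(M^{n+1},g)$ is closed and connected, with $n\geq2$. Norms, distances and integrals refer to $g$ unless another metric is indicated. Homology and cohomology are singular, with coefficients in $\Z_2$.

\medskip

{\bf Definition:} A \emph{closed embedded minimal hypersurface} is a nonempty compact set $\Sigma\subset M$ that is the support of a stationary integral $n$-varifold which, away from a closed set of Hausdorff dimension at most $n-7$ (empty if $n\leq 6$), is a smooth embedded hypersurface with multiplicity one.

\medskip

Fix a smooth even function $W$ with $W(s)=(1-s^2)^2/4$ on $[-2,2]$, $W'>0$ on $(1,\infty)$, and $W(s)=s^2$ for large $|s|$. Put $\sigma=\int_{-1}^1\sqrt{2W}$. For $\eps>0$ and $u\in H^1(M)$ let
$$
e_\eps(u)=\frac{\eps|du|^2}{2}+\frac{W(u)}{\eps},\qquad E(u)=\int_Me_\eps(u).
$$
The functional $E$ is even and of class $C^2$. We regard even functionals as functions on the Hilbert manifold
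$$
X=(H^1(M)\setminus\{0\})/\pm,
$$
and their sublevel sets as subsets of $X$. Let $\lambda\in H^1(X;\Z_2)$ be the class of the double cover.

We use the following known results.

\medskip

{\bf Sublinear growth} (Gaspar--Guaraco \cite{gg}): \textit{There is $C_0=C_0(M,g)$ such that, for every $k\geq1$ and all sufficiently small $\eps$,}
\begin{equation}\label{sublinear}
\lambda^k\neq0\quad\text{on }\{E<C_0k^{\frac1{n+1}}\}.
\end{equation}

In \cite{gg} this is stated as the existence of a compact symmetric set with this energy bound on whose quotient $\lambda^k$ does not vanish. The class is then nonzero on every open set containing that quotient. By truncation, the values of $W$ outside $[-1,1]$ are irrelevant.

\medskip

{\bf Limit interfaces} (\cite{ht}, \cite{tw}; see \cite{guaraco} for the Riemannian setting): \textit{Let $u_j$ solve $\eps_j^2\Delta u_j=W'(u_j)$ in an open subset of a Riemannian manifold of dimension $N+1$, with $\eps_j\to0$, $|u_j|\leq1$ and bounded energy. After passing to a subsequence, there is a stationary integral $N$-varifold $V$ such that both $e_{\eps_j}(u_j)$ and $2W(u_j)/\eps_j$ converge as measures to $\sigma\|V\|$, and $|u_j|\to1$ locally uniformly off $\supp\|V\|$. In any open set where the $u_j$ are stable, $V$ has stable regular part and optimal regularity: its singular set is empty if $N\leq6$, discrete if $N=7$, and of dimension at most $N-7$ in general.}

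\medskip

{\bf Regularity} (Wickramasekera \cite{wick}): \textit{A stationary integral $N$-varifold of codimension one with stable regular part and $\mathcal H^{N-1}$-null singular set has optimal regularity.}

\medskip

The Allen--Cahn energy is not monotone in the metric. We will correct this by letting the thickness of the interface vary from point to point. For a metric $g'$ and a smooth function $\beta>0$ on $M$, set
$$
E_{g',\beta}(u)=\int_M\Big(\frac{\eps|du|_{g'}^2}{2\beta}+\frac{\beta W(u)}{\eps}\Big)\,d{\rm vol}_{g'}.
$$
The next proposition adapts the bounded index argument of \cite{guaraco}.

\begin{prop}\label{limit}
Let $O\subset M$ be open and $\eps_j\to0$. Suppose that $|u_j|\leq1$ and, with $\eps=\eps_j$, that $E_{g',\beta}(u_j)\leq\Lambda$. Suppose also that $u_j$ is a critical point of $E_{g',\beta}$ of Morse index at most $k$ with respect to variations compactly supported in $O$. After passing to a subsequence, the measures $W(u_j)/\eps_j$ converge in $O$. If $\Sigma\subset O$ is the support of the limit, then $|u_j|\to1$ locally uniformly in $O\setminus\Sigma$. If $\Sigma$ is compact and nonempty, it is a closed embedded minimal hypersurface of $(M,g')$ with area at most $\Lambda/\sigma$.
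\end{prop}

\begin{proof}
Let $\T=\R/\Z$ and give $M\times\T$ the metric $\hat g=\beta^2g'+\beta^{-2n}d\theta^2$. Its volume element is $\beta\, d{\rm vol}_{g'}d\theta$. Therefore $E_{g',\beta}(u)$ is the usual Allen--Cahn energy of $u$, viewed as a function on $(M\times\T,\hat g)$. Also, for every hypersurface $\Gamma\subset M$,
\begin{equation}\label{same.area}
\area_{\hat g}(\Gamma\times\T)=\area_{g'}(\Gamma).
\end{equation}
The $u_j$ solve the Allen--Cahn equation in $O\times\T$. A subsequence has a limit varifold $V$ of dimension $n+1$ and mass at most $\Lambda/\sigma$. It is $\T$-invariant, with support $\Sigma\times\T$. This gives the statements on convergence.

Let $p\in O$. There is $\rho>0$ such that, for every $\rho'\in(0,\rho)$, infinitely many $u_j$ are stable in the annulus $B_\rho(p)\setminus \overline B_{\rho'}(p)$. Otherwise we would find $k+1$ disjoint annuli in each of which $u_j$ is unstable for all large $j$. Stability in an annulus implies stability in its product with $\T$: in the second variation, discard the nonnegative term containing the $\theta$-derivative and integrate slice by slice.

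So $V$ has stable regular part and optimal regularity in $(B_\rho(p)\setminus\{p\})\times\T$. The circle $\{p\}\times\T$ is $\mathcal H^n$-null, and by invariance it is either contained in the singular set or disjoint from it. Wickramasekera's theorem now gives optimal regularity in $B_\rho(p)\times\T$. Since the singular set of $V$ is a product with $\T$, the singular set of $\Sigma$ is empty if $n\leq6$, and has dimension at most $n-7$ otherwise.

By \eqref{same.area}, the regular part of $\Sigma$ is $g'$-minimal and has area at most $\Lambda/\sigma$. The monotonicity formula for $V$ bounds its area ratios. The usual cutoff argument across an $\mathcal H^{n-1}$-null set then shows that it is stationary with multiplicity one.
\end{proof}

\begin{lemm}\label{ball}
There are $r_0,c_0>0$ such that, if $r\leq r_0$ and $\eps$ is small in terms of $r$, then
$$
\int_Be_\eps(u)\geq c_0r^n
$$
for every ball $B$ of radius $r$ and every $u\in H^1(M)$ with $\int_Bu=0$.
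\end{lemm}

\begin{proof}
We may assume $\int_Be_\eps(u)\leq r^n$. Then $\int_B(|u|-1)^2\leq C\eps r^n$. Since $\int_Bu=0$, for small $\eps$ each of the sets $\{u\geq\frac12\}$ and $\{u\leq-\frac12\}$ fills at least a quarter of $B$. By the relative isoperimetric inequality, $\{u>s\}$ has perimeter at least $cr^n$ in $B$ for all $|s|<\frac12$. Conclude with $e_\eps(u)\geq\sqrt{2W(u)}\,|du|$ and the coarea formula.
\end{proof}

We will detect the distance from a set to the interface through the size of the exponential tail of a solution. This requires bounds in both directions.

\begin{lemm}\label{tails}
Let $A$ be a smooth symmetric bilinear form on $T^*M$ and $b$ a smooth function, with $|\xi|^2\leq A(\xi,\xi)\leq L|\xi|^2$ and $1\leq b\leq L$. Let $\eps\leq1$ and let $u\in H^1(M)$ solve
\begin{equation}\label{general.equation}
\eps^2{\rm div}(A\,du)=b\,W'(u).
\end{equation}
Then $u$ is smooth and $|u|\leq1$. Moreover, with $C=C(M,g,L)$ and $\kappa=1/(2\sqrt L)$:
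\begin{enumerate}
\item[(a)] $W(u(y))\leq Ce^{C\dist(x,y)/\eps}\,W(u(x))$ for all $x,y\in M$;
\item[(b)] if $K$ is compact, $d_0\geq\eps$, and $|u|\geq\frac12$ on $\{\dist(\cdot,K)\leq d_0\}$, then
$$
\int_Ke_\eps(u)\leq C\eps^{-1}e^{-2\kappa d_0/\eps}.
$$
\end{enumerate}
\end{lemm}

\begin{proof}
Smoothness and $|u|\leq1$ follow from elliptic regularity and the maximum principle. The nonnegative functions $v=1\pm u$ solve equations $\eps^2{\rm div}(A\,dv)=qv$ with $|q|\leq2L$. They satisfy a uniform Harnack inequality on balls of radius comparable to $\eps$. Chaining such balls from $x$ to $y$ gives (a), since $4W(u)=(1-u)^2(1+u)^2$.

For (b), put $v=1-|u|$. Where $|u|\geq\frac12$ we have $\eps^2{\rm div}(A\,dv)=qv$ with $q=b|u|(1+|u|)\geq\frac34$. Let
$$
\zeta=\exp\big(\kappa\,(d_0-\dist(\cdot,K))_+/\eps\big)-1.
$$
Testing the equation with $\zeta^2v$ gives
$$
\int\eps^2A(d(\zeta v),d(\zeta v))+q\zeta^2v^2=\int\eps^2A(d\zeta,d\zeta)v^2\leq\frac14\int(\zeta+1)^2v^2 .
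$$
The last term is at most $\frac12\int\zeta^2v^2+\frac12{\rm vol}(M)$. Hence $\int\eps^2|d(\zeta v)|^2+\zeta^2v^2\leq C$. On $K$, the function $\zeta$ is the constant $e^{\kappa d_0/\eps}-1$, and $W(u)\leq v^2$. This proves (b).
\end{proof}

A \emph{cube of complexes} is a family of chain complexes $C^I$ over $\Z_2$, indexed by $I\subset\{1,\dots,m\}$, together with commuting chain maps $\iota_i:C^I\to C^{I\setminus\{i\}}$ for $i\in I$. Its \emph{total complex} is
$$
\Tot(C)_j=\bigoplus_IC^I_{j-|I|},
$$
with differential $\partial+\sum_{i\in I}\iota_i$ on $C^I$. A short exact sequence of cubes gives a short exact sequence of total complexes. We call a complex \emph{$k$-acyclic} if its homology vanishes in all degrees $j\leq k$.

\begin{lemm}\label{cubes}
Let $C$ be a cube of complexes.
\begin{enumerate}
\item[(a)] If every $C^I$ is $k$-acyclic, then so is $\Tot(C)$.
\item[(b)] If, for some $i$, all the maps $\iota_i$ are isomorphisms, then $\Tot(C)$ is acyclic.
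\end{enumerate}
\end{lemm}

\begin{proof}
For (a), filter $\Tot(C)$ by the subcomplexes $\bigoplus_{|I|\leq l}C^I$. The successive quotients are sums of the complexes $C^I$, with degrees shifted upwards. In (b), $\Tot(C)$ is the mapping cone of an isomorphism between the total complexes of two opposite faces of the cube.
\end{proof}

The last lemma is needed only for Corollary B. Let $\mathcal M$ be the Polish space of smooth metrics on $M$.

\begin{lemm}\label{analytic}
Let $U_1,\dots,U_m$ be open. The metrics that have a closed embedded minimal hypersurface intersecting every $U_i$ form an analytic subset of $\mathcal M$.
\end{lemm}

\begin{proof}
By Allard's compactness theorem \cite{allard}, the pairs $(g',V)$, with $V$ a $g'$-stationary integral $n$-varifold, form a Polish space. By Allard's regularity theorem there is $\theta_n>1$ such that $V$ is a smooth hypersurface with multiplicity one away from the compact set $Z$ where its density is at least $\theta_n$. The density is upper semicontinuous, jointly in $g'$, $V$ and the point. Hence the conditions $Z=\emptyset$ and $\mathcal H^s_\infty(Z)<\delta$ are open, and $\dim Z\leq n-7$ is a $G_\delta$ condition. The conditions $\|V\|(U_i)>0$ are open. So the set in the statement is the projection of a $G_\delta$ set.
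\end{proof}

\section{Proof of the Main Theorem}

Fix $t\in(0,1]$, $r\leq r_0$ and points $p_i$ with $h_i\geq tg$ on $B_{2r}(p_i)$. Such a choice exists for any bumps. Put
$$
B_i=B_r(p_i),\qquad\delta=c_0tr^n.
$$

We first construct ordered energies for the metrics $g_I$. Choose smooth functions $1\leq w_i\leq1+t$, equal to $1+t$ on $B_i$ and to $1$ outside $B_{2r}(p_i)$. Write $d{\rm vol}_{g+h_i}=\mu_i\,d{\rm vol}_g$ and define
$$
D_i(u)=E_{g+h_i,\,w_i/\mu_i}(u)-E(u).
$$
Explicitly,
$$
D_i(u)=\int_M\frac\eps2\Big(\frac{\mu_i^2}{w_i}|du|^2_{g+h_i}-|du|^2\Big)+(w_i-1)\frac{W(u)}\eps .
$$
If $\nu_1,\dots,\nu_{n+1}$ are the eigenvalues of $g+h_i$ relative to $g$, then all $\nu_l\geq w_i$. In a $g$-orthonormal eigenframe,
$$
\mu_i^2|\xi|_{g+h_i}^2=\sum_j\Big(\prod_{l\neq j}\nu_l\Big)\xi_j^2\geq w_i^n|\xi|^2\geq w_i^2|\xi|^2.
$$
Thus both terms in the integrand of $D_i$ are nonnegative and supported in $\supp h_i$, and
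\begin{equation}\label{D.lower}
D_i(u)\geq t\int_{B_i}e_\eps(u).
\end{equation}
Since the supports are disjoint,
\begin{equation}\label{vertex}
E+\sum_{i\in I}D_i=E_{g_I,\beta_I},\qquad\text{where }\beta_I=\prod_{i\in I}\frac{w_i}{\mu_i}.
\end{equation}

The term $D_i$ does not vanish at a solution whose interface avoids $U_i$, although it is exponentially small there. We need the functionals to agree exactly near such solutions, so we switch $D_i$ off below an exponentially small threshold.

Choose $\phi_i\in C_c^\infty(U_i)$ with $0\leq\phi_i\leq1$ and $\phi_i=1$ on $\supp h_i$. Put $K_i=\supp\phi_i$, and fix $d_0>0$ so that $\{\dist(\cdot,K_i)\leq d_0\}\subset U_i$ for every $i$. Let $\chi:\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\eta>0$ define even $C^2$ functionals
$$
P_i(u)=\int_M\phi_i\frac{W(u)}\eps,\qquad R_i=D_i+P_i,\qquad G_I=E+\sum_{i\in I}\chi(R_i/\eta)\,D_i .
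$$
They satisfy
\begin{gather}
E=G_\emptyset\leq G_I\leq G_J\quad\text{if }I\subset J,\label{ordered}\\
G_{I\cup\{i\}}=G_I\quad\text{on the open set }\{R_i<\eta\},\label{equal}\\
G_{\{i\}}\geq E+D_i-2\eta.\label{G.lower}
\end{gather}
Their differentials are
$$
dG_I=dE+\sum_{i\in I}\big(\chi(R_i/\eta)+\alpha_i\big)\,dD_i+\sum_{i\in I}\alpha_i\,dP_i,\qquad \alpha_i=\chi'(R_i/\eta)\frac{D_i}\eta .
$$
We have $0\leq\alpha_i\leq2\sup\chi'$, because $D_i\leq R_i\leq2\eta$ wherever $\chi'(R_i/\eta)\neq0$. Consequently every critical point of $G_I$ solves an equation \eqref{general.equation} whose coefficients satisfy the hypotheses of Lemma \ref{tails}, with $L$ independent of $\eps$ and $\eta$. With the corresponding $\kappa$, we now fix
$$
\eta=e^{-\kappa d_0/\eps}.
$$

The same formula gives compactness for fixed $\eps$. A sequence on which $G_I$ is bounded is bounded in $H^1$, and along a subsequence the numbers $\chi(R_i/\eta)$ and $\alpha_i$ converge. With these numbers frozen, $dG_I$ is the sum of a linear isomorphism $H^1\to H^{-1}$ and a compact map. Hence any sequence on which $G_I$ is bounded and $dG_I$ converges has a convergent subsequence. In particular the Palais--Smale condition holds. Likewise the Hessian of $G_I$ is a compact perturbation of a positive isomorphism, so it is Fredholm and has finite index.

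\medskip

{\bf Definition:} A critical point $u$ of some $G_I$ is \emph{full} if $R_i(u)\geq\eta$ for every $i=1,\dots,m$.

\medskip

The first proposition shows that the cutoff does not create unwanted limits.

\begin{prop}\label{full}
Fix $k$ and $\Lambda$. Suppose that, for a sequence $\eps\to0$, some $G_I$ has a full critical point $u_\eps$ with $G_I(u_\eps)\leq\Lambda$ and Morse index at most $k$. Then some $g_J$ has a closed embedded minimal hypersurface of area at most $\Lambda/\sigma$ that intersects every $U_i$.
\end{prop}

\begin{proof}
After passing to a subsequence, $I$ and
$$
J=\{i\in I:R_i(u_\eps)\geq2\eta\}
$$
do not depend on $\eps$. Let $O=M\setminus\bigcup_{i\in I\setminus J}K_i$. Variations supported in $O$ do not affect the terms of $G_I$ with $i\in I\setminus J$. For $i\in J$ we have $\chi=1$ and $\chi'=\chi''=0$ at $R_i(u_\eps)/\eta$. By \eqref{vertex}, $u_\eps$ is therefore a critical point of $E_{g_J,\beta_J}$ in $O$, of index at most $k$, and $E_{g_J,\beta_J}(u_\eps)\leq\Lambda$. Let $\Sigma\subset O$ be the set given by Proposition \ref{limit}.

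Let $i\in I\setminus J$, so that $P_i(u_\eps)\leq2\eta$. Fix $\rho>0$. Since $K_i=\supp\phi_i$, compactness gives $c(\rho)>0$ with $\int_{B_{2\rho}(y)}\phi_i\geq c(\rho)$ whenever $\dist(y,K_i)\leq\rho$. For such $y$, Lemma \ref{tails}(a) yields
$$
\frac{W(u_\eps(y))}\eps\leq\frac{Ce^{2C\rho/\eps}}{c(\rho)}P_i(u_\eps)\leq\frac{2C}{c(\rho)}\,e^{(2C\rho-\kappa d_0)/\eps}.
$$
Choose $\rho$ with $2C\rho<\kappa d_0$. Then $W(u_\eps)/\eps\to0$ uniformly on the $\rho$-neighborhood of $K_i$. It follows that $\Sigma$ is compact, and that $|u_\eps|\to1$ locally uniformly in all of $M\setminus\Sigma$.

Suppose that $\Sigma\cap U_i=\emptyset$ for some $i\in\{1,\dots,m\}$. Then $|u_\eps|\geq\frac12$ on $\{\dist(\cdot,K_i)\leq d_0\}$ for small $\eps$, and Lemma \ref{tails}(b) gives
$$
R_i(u_\eps)\leq C\int_{K_i}e_\eps(u_\eps)\leq C\eps^{-1}\eta^2<\eta .
$$
This contradicts fullness. So $\Sigma$ intersects every $U_i$. In particular it is nonempty, and Proposition \ref{limit} completes the proof.
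\end{proof}

The second proposition is the main step. Without full critical points, every cycle can be moved into a union of smaller sublevel sets, with no loss in the level.

\begin{prop}\label{key}
Fix $\eps$, $k$ and $a<E(0)$. Suppose that no $G_I$ has a full critical point of Morse index at most $k$ in $\{G_I\leq a\}$. Then every $k$-cycle in $\{E<a\}$ is homologous in $X$ to a cycle in
$$
Y_a=\bigcup_{i=1}^m\{G_{\{i\}}<a\}.
$$
\end{prop}

\begin{proof}
Let $z$ be such a cycle. It is supported in $\{E<a-2\gamma\}$ for some $\gamma>0$. Put $a'=a-\gamma$.

\medskip

{\it Step 1: a common Morse perturbation.} We claim that there is an even function $\psi$ with $|\psi|<\gamma$ such that the functions $f_I=G_I+\psi$ satisfy the Palais--Smale condition and:
\begin{enumerate}
\item[(1)] all critical points of $f_I$ in $\{f_I\leq a'\}$ are nondegenerate;
\item[(2)] those of index at most $k$ lie in $\bigcup_i\{R_i<\eta\}$.
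\end{enumerate}
This is a version of the perturbation of Marino and Prodi \cite{marino-prodi}.

The set $\mathcal K_I\subset H^1(M)$ of critical points of $G_I$ with $G_I\leq a$ is compact and does not contain $0$. The unit vectors in the kernels of the Hessians at these points also form a compact set. Hence there is an orthogonal projection $\pi$ onto a finite-dimensional subspace $F\subset H^1(M)$ which, for every $I$, has no zero on $\mathcal K_I$ and is injective on each of these kernels.

For a symmetric endomorphism $Q$ of $F$, let
$$
\psi_Q(u)=\omega(|\pi u|^2)\,\langle Q\pi u,\pi u\rangle,
$$
where $\omega\in C_c^\infty(\R)$ is chosen so that $\omega(|\pi u|^2)=1$ near every $\mathcal K_I$. Then $\psi_Q\to0$ in $C^2$ as $Q\to0$. Its gradient is bounded and takes values in $F$. So $G_I+\psi_Q$ satisfies the Palais--Smale condition, and its critical points of level at most $a'$ accumulate only on $\mathcal K_I$ as $Q\to0$. The index is lower semicontinuous and $\bigcup_i\{R_i<\eta\}$ is open. The hypothesis therefore gives (2) for all small $Q$.

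At $u\in\mathcal K_I$, the vectors $\nabla\psi_Q(u)=2Q\pi u$ fill $F$. Together with the range of the Hessian they span $H^1(M)$, because $\pi$ is injective on the kernel. Thus $(u,Q)\mapsto\nabla(G_I+\psi_Q)(u)$ is a submersion near $\mathcal K_I\times\{0\}$. There its zero set is a $C^1$ manifold, of the same finite dimension as the space of endomorphisms $Q$. Sard's theorem for the projection $(u,Q)\mapsto Q$ gives (1), for all $I$ at once, for almost every small $Q$. This proves the claim.

\medskip

{\it Step 2: the total complex is $k$-acyclic.} By (1), the $f_I$ have finitely many critical points of level at most $a'$. Let $c_1<\dots<c_p=a'$ consist of $a'$ and the levels of all these points, for all $I$. The sets $\{f_I\leq a'\}$ are complete, since $f_I(0)\geq E(0)>a'$. Standard Morse theory (\cite[Chapter I]{chang}) gives $\{f_I<c_1\}=\emptyset$ and
\begin{equation}\label{regular.interval}
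H_*\big(\{f_I<c_{l+1}\},\{f_I\leq c_l\}\big)=0.
\end{equation}
Also, for any open set $\mathcal N\subset X$ and any $c\leq a'$,
\begin{equation}\label{critical.groups}
H_*\big(\mathcal N\cap\{f_I\leq c\},\,\mathcal N\cap\{f_I<c\}\big)=\bigoplus_u\Z_2[{\rm index}(u)],
\end{equation}
naturally in $\mathcal N$. Here $u$ runs over the critical points of $f_I$ in $\mathcal N$ of level $c$, and the bracket indicates the degree. To see \eqref{critical.groups}, remove these critical points from $\mathcal N\cap\{f_I\leq c\}$. A short gradient flow pushes any compact subset of what remains into $\mathcal N\cap\{f_I<c\}$. Excision then identifies the left side with the sum of the critical groups.

By \eqref{ordered}, the sublevel sets shrink as $I$ grows. So their singular chain complexes form cubes, with maps induced by inclusion. We claim that
$$
\mathcal T=\Tot\big(C_*(\{f_I\leq a'\})\big)
$$
is $k$-acyclic. Filter it by the sets $\{f_I<c_l\}$ and $\{f_I\leq c_l\}$. By \eqref{regular.interval} and Lemma \ref{cubes}(a), it suffices to show, for each $c=c_l$, that the cube
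$$
C^I=C_*\big(\{f_I\leq c\},\{f_I<c\}\big)
$$
has $k$-acyclic total complex.

Let $\mathcal P\subset X$ be the finite set of points that are critical for some $f_I$, with level $c$ and index at most $k$. By (2), these points have pairwise disjoint open neighborhoods $\mathcal N_u$, $u\in\mathcal P$, such that $\mathcal N_u\subset\{R_{i(u)}<\eta\}$ for some $i(u)$. Let
$$
C_u^I=C_*\big(\mathcal N_u\cap\{f_I\leq c\},\,\mathcal N_u\cap\{f_I<c\}\big).
$$
The inclusions give a short exact sequence of cubes
$$
0\longrightarrow\bigoplus_{u\in\mathcal P}C_u\longrightarrow C\longrightarrow \overline C\longrightarrow0 .
$$
By \eqref{equal}, all the maps $\iota_{i(u)}$ of $C_u$ are identities. So $\Tot(C_u)$ is acyclic by Lemma \ref{cubes}(b). By \eqref{critical.groups}, the homology of $\overline C^I$ has one generator for each critical point of $f_I$ of level $c$ outside $\bigcup_u\mathcal N_u$. All these points have index greater than $k$. So $\Tot(\overline C)$ is $k$-acyclic by Lemma \ref{cubes}(a). Hence $\Tot(C)$ is $k$-acyclic, and so is $\mathcal T$.

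\medskip

{\it Step 3: conclusion.} The cycle $z$ lies in $\{f_\emptyset\leq a'\}$, so it is a $k$-cycle of $\mathcal T$. By Step 2 it is the differential of an element $(y_I)$ of degree $k+1$. The component $I=\emptyset$ of this identity reads
$$
z=\partial y_\emptyset+y_{\{1\}}+\dots+y_{\{m\}} .
$$
Each $y_{\{i\}}$ is a $k$-chain in $\{f_{\{i\}}\leq a'\}\subset\{G_{\{i\}}<a\}$. Their sum is the required cycle.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\ell$ be the least positive integer with
$$
\frac{\ell\delta}2>C_0(m\ell)^{\frac1{n+1}},
$$
and put $k=m\ell$ and $\Lambda=C_0k^{\frac1{n+1}}$. Then $\ell\leq1+m^{\frac1n}(2C_0/\delta)^{\frac{n+1}n}$. Since $\delta\leq c_0r_0^n$, this gives
\begin{equation}\label{Lambda}
\Lambda\leq C\Big(\frac m\delta\Big)^{1/n}\leq\frac{C'}r\Big(\frac mt\Big)^{1/n},
\end{equation}
with constants depending only on $n$, $C_0$, $c_0$ and $r_0$.

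Let $\eps$ be so small that \eqref{sublinear} holds for $k$, that Lemma \ref{ball} applies to the balls $B_i$, that $E(0)>\Lambda$, and that $4\eta\leq\delta$. We claim that some $G_I$ has a full critical point of level at most $\Lambda$ and index at most $k$. The theorem then follows from Proposition \ref{full} and \eqref{Lambda}.

Suppose the claim is false. We show that, for $m\leq j\leq k$ and $a\leq\Lambda$,
\begin{equation}\label{descent}
\lambda^j\neq0\text{ on }\{E<a\}\quad\Longrightarrow\quad\lambda^{j-m}\neq0\text{ on }\{E<a-\delta/2\}.
\end{equation}
Since $\Z_2$ is a field, $\lambda^j$ evaluates nontrivially on some $j$-cycle in $\{E<a\}$. Proposition \ref{key}, applied with $j$ in place of $k$, shows that $\lambda^j\neq0$ on $Y_a$.

Let
$$
Z=\Big\{u\in X:\int_{B_i}u=0\text{ for }i=1,\dots,m\Big\}.
$$
These $m$ integrals define a map $X\setminus Z\to\mathbb{RP}^{m-1}$ that pulls the class of the double cover back to $\lambda$. So $\lambda^m=0$ on $X\setminus Z$. On $Z$, Lemma \ref{ball} and \eqref{D.lower} give $D_i\geq\delta$ for every $i$. By \eqref{G.lower} we get $G_{\{i\}}\geq E+\delta/2$ on $Z$. Therefore $Y_a$ is covered by the two open sets $X\setminus Z$ and $\{E<a-\delta/2\}$. If $\lambda^{j-m}$ vanished on the second one, the cup product $\lambda^j=\lambda^m\smile\lambda^{j-m}$ would vanish on $Y_a$. This proves \eqref{descent}.

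Start from \eqref{sublinear} and apply \eqref{descent} $\ell$ times. We find that $\lambda^0=1$ is nonzero on $\{E<\Lambda-\ell\delta/2\}$. But this set is empty, because $E\geq0$ and $\Lambda<\ell\delta/2$. This contradiction proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary A]
Suppose $s<s'$ and $g+sh$ is a metric. The Main Theorem, with $m=1$, base metric $g+sh$ and bump $(s'-s)h$, shows that $s$ and $s'$ cannot both be exceptional.

Now let $0\leq s<s'\leq1$. The metrics $g+sh$ form a compact smooth family and their Allen--Cahn energies are uniformly comparable. So $C_0$, $c_0$ and $r_0$ can be chosen independently of $s$. There are $c\in(0,1]$ and $r\leq r_0$, independent of $s$, such that $h\geq c\,(g+sh)$ on a $(g+sh)$-ball of radius $2r$. By \eqref{Lambda} with $t=c(s'-s)$, one of the two metrics has a closed embedded minimal hypersurface that intersects $U$ and has area at most $C(s'-s)^{-1/n}$. If neither has one of area at most $\Lambda$, then $s'-s<(C/\Lambda)^n$.
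\end{proof}

\begin{proof}[Proof of Corollary B]
Fix a countable basis of nonempty open subsets of $M$. Let $U_1,\dots,U_m$ be pairwise disjoint members of it, and let $\mathcal B\subset\mathcal M$ be the set of metrics with no closed embedded minimal hypersurface intersecting every $U_i$. A metric outside all of these countably many sets $\mathcal B$ has property $(D)$. So it suffices to show that each $\mathcal B$ has probability zero in (i) and is meager in (ii). By Lemma \ref{analytic}, the preimage of $\mathcal B$ under a continuous map from a Polish space is universally measurable and has the Baire property (\cite{kechris}).

(i) Let $\mathcal A\subset[0,1]^{\mathbb N}$ be the event $g+\sum_j\xi_jh_j\in\mathcal B$, and suppose $\mathbb P(\mathcal A)>0$. Let $\xi'$ be an independent copy of $\xi$, and put $p=\mathbb P(\xi_1\neq\xi_1')>0$. Approximating $\mathcal A$ in measure, we find an event $\mathcal A'$, depending only on finitely many coordinates $\xi_1,\dots,\xi_N$, with
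$$
\mathbb P(\mathcal A'\setminus\mathcal A)<(p/2)^m\,\mathbb P(\mathcal A').
$$
Each $U_i$ contains the supports of infinitely many $h_j$, so we can choose $j_i>N$ with $\supp h_{j_i}\subset U_i$.

For $I\subset\{1,\dots,m\}$, let $\xi^I$ be obtained from $\xi$ by replacing $\xi_{j_i}$ with $\xi'_{j_i}$ for $i\in I$. Condition on $\xi\in\mathcal A'$. Each of the $2^m$ sequences $\xi^I$ then lies outside $\mathcal A$ with probability less than $(p/2)^m$. The event that $\xi_{j_i}\neq\xi'_{j_i}$ for all $i$ has probability $p^m$. Hence, for some outcome, this event occurs and all the $\xi^I$ lie in $\mathcal A$. The corresponding $2^m$ metrics lie in $\mathcal B$. They arise from the smallest one by adding subsets of the bumps $|\xi_{j_i}-\xi'_{j_i}|\,h_{j_i}$. This contradicts the Main Theorem.

(ii) If $\mathcal B$ is not meager, it is comeager in a nonempty open set $\mathcal V\subset\mathcal M$. Choose bumps $h_i$ in $U_i$ so small that the open set $\bigcap_I\big(\mathcal V-\sum_{i\in I}h_i\big)$ is nonempty. By Baire's theorem, this set contains a metric $g$ with $g_I\in\mathcal B$ for all $I$. This again contradicts the Main Theorem. In a conformal class the argument is the same, with each $h_i$ a nonnegative function times a fixed metric of the class.
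\end{proof}

\end{document}
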